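\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb{C}}}
\newcommand\R{{\mathbb{R}}}
\renewcommand\P{{\mathbb{P}}}
\newcommand\E{{\mathbb{E}}}
\newcommand\Var{\mathrm{Var}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Fluctuations of higher derivatives]{Fluctuations of higher derivatives of random polynomials with independent roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_n$ be the polynomial whose $n$ roots are drawn independently from a compactly supported measure on $\C$ satisfying a Frostman condition of any positive exponent. We determine the fluctuations of the zeros of $P_n^{(k)}$ when $k$ is proportional to $n$. Their linear statistics converge at the optimal rate $n^{-1/2}$ and obey a central limit theorem with explicit centering and variance. Neither symmetry nor a density is assumed.

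When the roots lie on a curve such as the unit circle, a second, non-Gaussian scale appears. At distances of order $n^{-1/3}$ the zeros condense on filaments, and their rescaled counting measure converges to the shock measure of Burgers turbulence with white noise initial data. Both results come from a deterministic inequality, valid for every polynomial and every order of differentiation, which in the random model determines $\log|P_n^{(k)}(z)|$ up to an error $O(\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

The Gauss--Lucas theorem confines the zeros of all derivatives of a polynomial to the convex hull of its roots, but it says little about where in this set they lie. For random polynomials one may hope for a full statistical description, consisting of a law of large numbers, the fluctuations around it, and the finer patterns seen in simulations. This paper concerns the last two, for derivatives whose order is comparable to the degree.

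Let $\xi_1,\xi_2,\dots$ be independent with a common law $\mu$ on $\C$, and for $1\le k<n$ put
\[
P_n(z)=\prod_{i=1}^n(z-\xi_i),\qquad \mu_{P_n^{(k)}}=\frac1{n-k}\sum_{P_n^{(k)}(\zeta)=0}\delta_\zeta ,
\]
where zeros are counted with multiplicity. The convergence $\mu_{P_n'}\to\mu$ was conjectured by Pemantle and Rivin \cite{PR13}. It was proved in probability by Kabluchko \cite{Kab15} and almost surely by Angst, Malicet and Poly \cite{AMP24}. Byun, Lee and Reddy \cite{BLR22} treated fixed $k$, and Michelen and Vu \cite{MV24} allowed $k$ to grow almost like $\log n$. Angst, Nguyen and Poly \cite{ANP26}, whose paper is our starting point, reached $k=o(n/\log n)$ for a large class of measures. Zhu \cite{Zhu26} then settled the case $k=o(n)$ for every $\mu$.

\medskip
When $k/n\to t\in(0,1)$ the zeros move by a macroscopic distance. For rotationally invariant $\mu$, the limit was predicted by O'Rourke and Steinerberger \cite{OS21} and by Hoskins and Kabluchko \cite{HK23}. The prediction was recently confirmed by O'Rourke \cite{OR26} and by Jalowy \cite{Jal26}, who also covers other measures under a uniqueness condition on a self-consistent equation.

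Much less is known beyond the law of large numbers. For $k=1$ there are precise results of Kabluchko and Seidel \cite{KS19} and of O'Rourke and Williams \cite{OW20}. For $k=o(n)$ and bounded densities, a rate of convergence is given in \cite{Jal26}. For complex roots and $k\sim tn$, we know of no earlier limit theorem for the fluctuations of the zeros. Simulations also show that the zeros gather along lines, and a rigorous description of this line formation is posed as an open problem in \cite{Jal26}.

\medskip
The difficulty is one of precision. The zeros are recovered from the identity
\begin{equation}\label{eq:PL}
\sum_{P_n^{(k)}(\zeta)=0}\varphi(\zeta)=\frac1{2\pi}\int_\C F_{n,k}\,\Delta\varphi\,dm,\qquad F_{n,k}(z):=\log\frac{|P_n^{(k)}(z)|}{k!},
\end{equation}
where $\varphi\in C_c^2(\C)$ and $m$ is the Lebesgue measure. A law of large numbers requires $F_{n,k}$ up to an error $o(n)$. A central limit theorem requires an error $o(\sqrt n)$, and the lines turn out to require $o(n^{1/3})$. Now $P_n^{(k)}(z)/P_n(z)$ is a polynomial of degree $k$ in the independent variables $1/(z-\xi_i)$. General anti-concentration bounds, such as the Carbery--Wright inequality \cite{CW01} used in \cite{ANP26}, lose at least a factor exponential in $k$. We will lose only a power of $n$.

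Two definitions are needed to state the results. We write
\[
U_\nu(z)=\int\log|z-\xi|\,d\nu(\xi),\qquad g_\nu(z)=\int\frac{d\nu(\xi)}{z-\xi}
\]
for the logarithmic potential and the Cauchy transform of a measure $\nu$.

\begin{definition}[Frostman measures]
A probability measure $\mu$ on $\C$ is a \emph{Frostman measure} if it has compact support and there are $A>0$ and $\alpha\in(0,1]$ such that $\mu(D(x,r))\le Ar^\alpha$ for all $x\in\C$ and $r>0$.
\end{definition}

\begin{definition}[Pass level]
Let $U:\C\to[-\infty,\infty)$ be continuous, with $U(w)=\log|w|+O(1)$ at infinity. For $0<t<1$ and $U(z)>-\infty$, set
\[
H_t[U](z)=\sup_{\sigma}\ \inf_{w\in\sigma}\ \big(U(w)-t\log|w-z|\big),
\]
where $\sigma$ ranges over the paths from $z$ to $\infty$. We also set $H_0[U]=U$.
\end{definition}

The function $U(w)-t\log|w-z|$ has infinite peaks at $z$ and at $\infty$, and $H_t[U](z)$ is the height of the mountain pass between them. For a Frostman measure $\mu$, Lemma \ref{lm:limit} below shows that
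\[
\mu_t:=\frac1{2\pi(1-t)}\,\Delta H_t[U_\mu],\qquad 0\le t<1,
\]
is a probability measure. It provides the centering of the linear statistics
\[
L_{n,k}(\varphi)=(n-k)\Big(\int\varphi\,d\mu_{P_n^{(k)}}-\int\varphi\,d\mu_{k/n}\Big).
\]

\begin{theorem}[Main theorem]\label{thm:main}
Let $\mu$ be a Frostman measure and let $\varphi\in C^2_c(\C)$ be real valued.
\begin{enumerate}
\item\label{it:rate} \textup{[Optimal rate]} There is $C=C(\mu,\varphi)$ such that $\E|L_{n,k}(\varphi)|\le C\sqrt n$ for all $1\le k<n$.
\item\label{it:clt} \textup{[Gaussian fluctuations]} Let $1\le k_n<n$ and $k_n/n\to t\in[0,1)$. If $t=0$, assume that $g_\mu\ne0$ almost everywhere. Then
\[
w_t(z)=z+\frac{t}{(1-t)g_{\mu_t}(z)}
\]
is defined almost everywhere, the function
\[
\Lambda_t\varphi(\xi)=\frac1{2\pi}\int_\C\log|w_t(z)-\xi|\,\Delta\varphi(z)\,dm(z)
\]
belongs to $L^2(\mu)$, and
\[
\frac{L_{n,k_n}(\varphi)}{\sqrt n}-\frac1{\sqrt n}\sum_{i=1}^n\Big(\Lambda_t\varphi(\xi_i)-\int\Lambda_t\varphi\,d\mu\Big)\xrightarrow[n\to\infty]{\P}0 .
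\]
In particular, $L_{n,k_n}(\varphi)/\sqrt n$ converges in law to a centered Gaussian variable of variance $\Var(\Lambda_t\varphi(\xi_1))$, jointly for finitely many pairs $(t,\varphi)$.
\end{enumerate}
\end{theorem}

The order $\sqrt n$ cannot be improved when $k/n$ stays away from $1$, because the zeros of $P_n^{(k)}$ add up to $\frac{n-k}n\sum_i\xi_i$. In the regime $k=o(n)$ of \cite{ANP26,Zhu26} we have $\Lambda_0\varphi=\varphi$, so the fluctuations are those of the roots themselves, although the centering must still be moved from $\mu$ to $\mu_{k/n}$. The following examples indicate the scope of the theorem.

\begin{enumerate}
\item \emph{Planar densities.} By H\"older's inequality, a compactly supported density in $L^q$ with $q>1$ defines a Frostman measure.
\item \emph{Singular measures.} Bounded densities on compact smooth arcs, the natural measure on the middle-thirds Cantor set, and finite mixtures of all these are Frostman measures. Atoms and unbounded supports are not covered.
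\item \emph{Rotationally invariant measures.} Comparing the outward ray from $z$ with circles centered at the origin gives $H_t[U_\mu](z)=\inf_{r>0}\big(U_\mu(|z|+r)-t\log r\big)$. This is the function found in \cite{OR26}, so $\mu_t$ is the limit predicted in \cite{OS21,HK23}.
\end{enumerate}

Our second result describes line formation when the roots lie on a curve. Let $\Gamma(s)$ be a smooth arc parametrized by arclength. Suppose that near $w_0=\Gamma(0)$ the measure $\mu$ is carried by $\Gamma$ and equals $\varrho(s)\,ds$, with $\varrho$ smooth and positive. Classically, $U_\mu$ is then smooth up to the arc from either side. Fix $t\in(0,1)$ and put
\begin{equation}\label{eq:coord}
V_z(w)=U_\mu(w)-t\log|w-z|,\qquad u=U_\mu\circ\Gamma,\qquad z(s,p)=\Gamma(s)-\frac{t\,\Gamma'(s)}{u'(s)+ip}.
\end{equation}
As $p$ ranges over $\R$, the points $z(s,p)$ are those $z$ for which $V_z\circ\Gamma$ is stationary at $s$.

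\begin{definition}[Sharp pass]\label{def:sharp}
A point $z\neq w_0$ has a \emph{sharp pass} at $w_0$ if the following hold.
\begin{enumerate}[(a)]
\item There is a loop winding around $z$, contained in $\Gamma$ near $w_0$, on which $V_z$ attains its maximum only at $w_0$. Moreover, $(V_z\circ\Gamma)''(0)=-1/\tau$ for some $\tau>0$.
\item There is a path from $z$ to $\infty$, visiting $w_0$ once and crossing $\Gamma$ there along a normal segment, on which $V_z$ attains its minimum only at $w_0$. Moreover, the derivatives of $V_z$ at $w_0$ in the two normal directions are both positive.
\end{enumerate}
\end{definition}

Let $B$ be a standard two-sided Brownian motion. For $x\in\R$ and $\tau>0$, let $\mathcal Y(x,\tau)$ be the largest maximizer in
\begin{equation}\label{eq:HL}
\Psi(x,\tau)=\max_{y\in\R}\Big(\pi\sqrt{\varrho(0)}\,B(y)-\frac{(x-y)^2}{2\tau}\Big).
\end{equation}
By the Hopf--Lax formula, $v=(x-\mathcal Y)/\tau$ is the entropy solution of the Burgers equation $\partial_\tau v+v\,\partial_xv=0$ started from white noise. For each $\tau$, the nondecreasing function $\mathcal Y(\cdot,\tau)$ is almost surely a step function with locally finitely many jumps, the shocks of $v$; see Groeneboom \cite{Gro89} and also \cite{Abr13}.

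\begin{theorem}\label{thm:burgers}
Let $\mu$ be a Frostman measure as above and let $k=\lfloor tn\rfloor$. Let $J$ be an open interval such that, for every $p\in J$, the point $z(0,p)$ has a sharp pass at $w_0$, with constant $\tau(p)$. Then $(s,p)$ are smooth coordinates near the arc $z(0,J)$, and for every $\psi\in C_c^\infty(\R\times J)$,
\[
\frac1{n^{2/3}}\sum_{P_n^{(k)}(\zeta)=0}\psi\big(n^{1/3}s(\zeta),p(\zeta)\big)\xrightarrow[n\to\infty]{\rm law}\frac1{2\pi}\int_J\int_\R\psi(x,p)\,d_x\mathcal Y\big(x,\tau(p)\big)\,dp ,
\]
where the sum runs over the zeros in the coordinate patch.
\end{theorem}

The basic example is the uniform measure on the unit circle. Here $U_\mu=\log^+|\cdot|$, $\varrho=1/2\pi$ and $z(s,p)=(1-t/p)e^{is}$. For $0<r<1-t$, the function $V_r$ decreases on $(r,1]$ and increases on $[1,\infty)$, with nonzero slopes at $1$. Hence the unit circle and the ray $[r,\infty)$ show that $r$ has a sharp pass at $1$. The theorem applies with $J=(t,1)$, which by rotation covers all the mass of $\mu_t$. Writing the zeros as $re^{i\theta}$ and putting $x=n^{1/3}\theta$, we find that $n^{-2/3}$ times their counting measure converges in law to
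\[
\frac{t}{2\pi(1-r)^2}\;d_x\mathcal Y\Big(x,\frac{(1-r)^2}{tr}\Big)\,dr,\qquad x\in\R,\quad 0<r<1-t .
\]
Thus, although $\mu_t$ has a smooth positive density, the local limit is carried by a discrete family of curves. The zeros lie along filaments about $n^{-1/3}$ apart, each holding about $n^{2/3}$ zeros. The radius plays the role of time, and the filaments merge like shocks as they approach the origin.

For $p$ in a compact subinterval of $J$, Definition \ref{def:sharp} is stable under small smooth perturbations of the curve and of the density, so the phenomenon does not depend on symmetry. Theorem \ref{thm:burgers} addresses the line formation problem for such curves; it says nothing about planar densities.

\medskip
Both theorems rest on the following estimate, whose first part involves no randomness. Let $P(w)=\prod_{i=1}^n(w-\xi_i)$, $1\le k<n$ and $P(z)\ne0$. Define
\[
M=\sup_\sigma\inf_{w\in\sigma}\frac{|P(w)|}{|w-z|^k},\qquad b_i=\frac{z-\xi_i}{k!}\,\frac{d^k}{dz^k}\frac{P(z)}{z-\xi_i},
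\]
with $\sigma$ again ranging over the paths from $z$ to $\infty$. Thus $\log M=nH_{k/n}[\frac1n\log|P|](z)$. The ratio $b_i/P(z)$ is the $k$-th elementary symmetric function of the numbers $1/(z-\xi_j)$, $j\neq i$, and therefore
\begin{equation}\label{eq:avg}
\frac{P^{(k)}(z)}{k!}=\frac1{n-k}\sum_{i=1}^nb_i .
\end{equation}

\begin{theorem}\label{thm:size}
With the notation above, the following hold.
\begin{enumerate}
\item\label{it:det} \textup{[Arbitrary roots]} There is an absolute constant $C$ such that
\[
\frac{M}{Cn^4}\le\max_{1\le i\le n}|b_i|\le 2nM .
\]
In particular, $|P^{(k)}(z)|/k!\le 2n^2M$.
\item\label{it:ball} \textup{[Random roots]} If the $\xi_i$ are independent samples from a Frostman measure $\mu$ of exponent $\alpha$, and $K$ is compact, then for all $z\in K$, $1\le k<n$ and $\delta>0$,
\[
\P\big(|P^{(k)}(z)|/k!\le\delta M\big)\le C(\mu,K)\,n^5\delta^\alpha .
\]
\end{enumerate}
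\end{theorem}

The derivative itself admits no deterministic lower bound: for $P=w^n-1$ and $z=0$ it vanishes, while $M\geq1$. Part \eqref{it:det} says that such cancellation can always be undone by deleting one root. In part \eqref{it:ball}, the exponent of $\delta$ does not depend on $k$.

Estimating a Cauchy integral by the height of a pass is the classical idea of steepest descent. It has been carried out for powers of a fixed polynomial by B\o gvad, H\"agg and Shapiro \cite{BHS24}, and for atomic measures in \cite{HS26}, through the local analysis of a saddle point. We use instead an exact identity, Lemma \ref{lm:identity}, which needs no information about the saddles. It was suggested by the twisted period relations of Cho and Matsumoto \cite{CM95}. The proof of Theorem \ref{thm:size} is given in the last section and is independent of the rest of the paper.

\section{Proof of Theorem \ref{thm:main}}\label{sec:clt}

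We write $U=U_\mu$ and fix $R$ such that $\mu$ is supported in $D(0,R)$. The point $z$ ranges over a compact set $K$, and constants may depend on $\mu$ and $K$. The norm $\|\cdot\|_\infty$ is taken over $\C$, and $\partial=\partial/\partial z$.

Directly from the definition, $H_t$ is monotone in $U$, commutes with translations of the plane, and satisfies
\begin{equation}\label{eq:contr}
|H_t[U_1](z)-H_t[U_0](z)|\le\|U_1-U_0\|_\infty .
\end{equation}
In particular, $H_t[U]$ inherits the modulus of continuity of $U$. Every path from $z$ to $\infty$ meets every loop $\gamma$ winding around $z$, so
\begin{equation}\label{eq:loop}
H_t[U](z)\le\max_{w\in\gamma}\big(U(w)-t\log|w-z|\big).
\end{equation}

\subsection{Regularization}
Put $\eta=n^{-6/\alpha}$. Let $\chi$ be a fixed smooth radial probability density supported in the unit disk, and let $\ell_\eta$ be the convolution of $\log|\cdot|$ with $\eta^{-2}\chi(\cdot/\eta)$. Then $\ell_\eta\ge\log|\cdot|$, with equality outside $D(0,\eta)$. Also $\ell_\eta\ge\log\eta-C$ and $|\nabla\ell_\eta|\le C/\eta$. Define
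\[
\widehat U_n(w)=\frac1n\sum_{i=1}^n\ell_\eta(w-\xi_i),\qquad \overline U_n=\E\,\widehat U_n,\qquad X_n=\sqrt n\,(\widehat U_n-\overline U_n).
\]
If $|w-w'|\le\delta$, then
\begin{equation}\label{eq:logdiff}
\Big|\log\frac{|w-\xi|}{|w'-\xi|}\Big|\le\log\Big(1+\frac\delta{|w-\xi|}\Big)+\log\Big(1+\frac\delta{|w'-\xi|}\Big).
\end{equation}
The square of the first term on the right has integral $\int_0^\infty2y\,\mu(D(w,\delta/(e^y-1)))\,dy\le C\delta^\alpha$ with respect to $\mu$, and the second term is similar. Hence
\begin{equation}\label{eq:var}
\int\big(\log|w-\xi|-\log|w'-\xi|\big)^2d\mu(\xi)\le C|w-w'|^\alpha .
\end{equation}
By Jensen's inequality, the same bound holds for $\ell_\eta$, and
\begin{equation}\label{eq:moll}
\int\big(\ell_\eta(w-\xi)-\log|w-\xi|\big)^2d\mu(\xi)\le Cn^{-6}.
\end{equation}
So $U$ is H\"older continuous and $\|\overline U_n-U\|_\infty\le Cn^{-3}$.

The first of the next two lemmas replaces the derivative by a pass level. The second controls the field $X_n$.

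\begin{lemma}\label{lm:compare}
For $z\in K$ and $1\le k<n$, we have $\E\big|F_{n,k}(z)-nH_{k/n}[\widehat U_n](z)\big|\le C\log n$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:size} gives $\E|F_{n,k}(z)-\log M|\le C\log n$. Put $N=nH_{k/n}[\widehat U_n](z)$. By monotonicity and by \eqref{eq:loop} for a circle of radius $1$, we have $\log M\le N\le Cn$. It remains to bound $\E(N-\log M)$.

Let $\mathcal G$ be the event that $z,\xi_1,\dots,\xi_n$ are at mutual distances greater than $3n\eta$. Then $\P(\mathcal G^c)\le Cn^2(n\eta)^\alpha\le Cn^{-3}$. On $\mathcal G$, the closed disks of radius $\eta$ about the roots are disjoint, and $n\widehat U_n=\log|P_n|$ off their interiors. On each boundary circle, $\log|P_n(w)|-k\log|w-z|$ oscillates by at most $(n+k)\cdot2\eta/(2n\eta)\le2$. Given a path from $z$ to $\infty$, treat the disks one at a time, and replace the part of the path between its first and last visits by an arc of the boundary circle. This shows that $\log M\ge N-2$ on $\mathcal G$.

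In all cases, some ray from $z$ makes an angle at least $\pi/n$ with every vector $\xi_i-z$. On this ray $|w-\xi_i|\ge n^{-1}\max(|w-z|,|z-\xi_i|)$, so $M\ge n^{-n}\prod_{i>k}|z-\xi_i|$. Therefore $N-\log M$ has $L^2(\P)$ norm at most $Cn\log n$. By the Cauchy--Schwarz inequality, the contribution of $\mathcal G^c$ is bounded.
\end{proof}

\begin{lemma}\label{lm:chain}
Let $\mathcal D$ be a closed disk of radius $r$ inside a fixed compact set, and let $\beta\in(0,1]$. Suppose that $\mu(D(x,\ep))\le C\ep^\beta$ for all $\ep>0$ and all $x$ within distance $\eta$ of $\mathcal D$, as is always the case for $\beta=\alpha$. Then for $0<\delta\le2r$,
\[
\E\sup_{\substack{w,w'\in\mathcal D\\|w-w'|\le\delta}}|X_n(w)-X_n(w')|\le C\delta^{\beta/2}\sqrt{\log(4r/\delta)}+C\frac{\log^3n}{\sqrt n}.
\]
Moreover, $\E\|X_n\|_\infty\le C$.
\end{lemma}

\begin{proof}
On $\mathcal D$, the bound \eqref{eq:var} holds for $\ell_\eta$ with exponent $\beta$, and $|\ell_\eta(w-\xi_i)|\le C\log n$. By Bernstein's inequality and the resulting maximal inequality \cite[Lemmas 2.2.9 and 2.2.10]{VW96}, the largest of $N\geq2$ increments of $X_n$ over distances at most $\ep$ has expected modulus at most
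\begin{equation}\label{eq:bern}
C\ep^{\beta/2}\sqrt{\log N}+Cn^{-1/2}\log n\log N .
\end{equation}
Take nets of $\mathcal D$ with mesh $2^{-j}\delta$ and cardinality at most $C(2^jr/\delta)^2$, for $j=0,1,\dots$, and stop as soon as the mesh is below $\eta/n$. This takes $O(\log n)$ steps. Apply \eqref{eq:bern} to the pairs of points of the first net at distance at most $3\delta$, and to the links between consecutive nets. The sum of these bounds has the stated form. Since $X_n$ is Lipschitz with constant $C\sqrt n/\eta$, passing to the last net costs $O(n^{-1/2})$. If $\delta\le\eta/n$, this Lipschitz bound alone suffices.

Finally, $X_n$ is harmonic for $|w|>R+1$ and vanishes at infinity, so its maximum modulus is attained in $|w|\le R+1$. As $\E X_n(0)^2\le C$, the last claim follows from the first.
\end{proof}

\subsection{Optimal rate}
Combining Lemmas \ref{lm:compare} and \ref{lm:chain} with \eqref{eq:contr}, we obtain
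\begin{equation}\label{eq:rate}
\E\big|F_{n,k}(z)-nH_{k/n}[U](z)\big|\le C\sqrt n,\qquad z\in K,\quad1\le k<n .
\end{equation}
By \eqref{eq:PL}, this proves Theorem \ref{thm:main} \eqref{it:rate}, once $\mu_t$ is known to be a measure. This is part of the next lemma, which holds for every Frostman measure.

\begin{lemma}\label{lm:limit}
The function $H_t[U](z)$ is bounded on $[0,1)\times K$ and continuous in $t$. For $t$ in a compact subset of $(0,1)$, the function $H_t[\widetilde U](z)$ is Lipschitz in $t$, uniformly over $z\in K$ and continuous $\widetilde U$ with $\|\widetilde U-U\|_\infty\le1$. Moreover, there are a constant $c_t$ and a probability measure $\mu_t$, supported in the convex hull of the support of $\mu$, such that
\[
H_t[U]=(1-t)U_{\mu_t}+c_t\quad\text{almost everywhere.}
\]
\end{lemma}

\begin{proof}
We have $U(w)\ge\log(1+|w-z|)-C$. Together with \eqref{eq:loop}, this gives boundedness. For $t$ in a compact subset of $(0,1)$, the function $\widetilde U(w)-t\log|w-z|$ exceeds the pass level by at least $1$ outside a fixed annulus centered at $z$. On the annulus it is Lipschitz in $t$, and hence so is the pass level.

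As $t\to0$, small circles in \eqref{eq:loop} give $\limsup H_t[U](z)\le U(z)$. By the maximum principle, the component of $\{U>U(z)-\ep\}$ containing $z$ is unbounded, so it contains a path from $z$ to $\infty$. Since $U(w)-t\log|w-z|\ge(1-t)U(w)-Ct$, we get $\liminf H_t[U](z)\ge U(z)-\ep$. This proves continuity at $t=0$.

For the last claim, let $t>0$ and $k=\lfloor tn\rfloor$. By \eqref{eq:rate}, the functions
\[
\frac1nF_{n,k}=\frac1n\log\binom nk+\frac{n-k}n\,U_{\mu_{P_n^{(k)}}}
\]
converge to $H_t[U]$ in $L^1_{\rm loc}$, almost surely along a subsequence. By the Gauss--Lucas theorem, the measures $\mu_{P_n^{(k)}}$ are supported in the convex hull of the support of $\mu$. Any weak limit along this subsequence is the required $\mu_t$.
\end{proof}

\subsection{Gaussian fluctuations}
We need to linearize $H_t$ at $U$, although $U$ need not be differentiable and the pass may be degenerate. We do so by interpolating between smooth potentials. The proof of the next lemma is the standard argument that a minimax solves a Hamilton--Jacobi equation almost everywhere, which goes back to Chaperon and Sikorav; see \cite{Cha91}.

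\begin{lemma}\label{lm:interp}
Let $U_0,U_1$ be the potentials of two smooth probability densities supported in $D(0,R+1)$, and let $0<t<1$. Put $U_\theta=(1-\theta)U_0+\theta U_1$ and $\Phi(z,\theta)=H_t[U_\theta](z)$. For almost every $(z,\theta)\in\C\times(0,1)$, we have $\partial\Phi\neq0$, and the point $w(z,\theta)=z+t/(2\partial\Phi(z,\theta))$ satisfies
\begin{equation}\label{eq:wbound}
|w(z,\theta)|\le R+1+\frac{|z|+R+1}{1-t}.
\end{equation}
For almost every $z$,
\[
H_t[U_1](z)-H_t[U_0](z)=\int_0^1(U_1-U_0)\big(w(z,\theta)\big)\,d\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:contr} and translation invariance, $\Phi$ is Lipschitz. The function $V_{z,\theta}(w)=U_\theta(w)-t\log|w-z|$ is smooth on $\C\setminus\{z\}$ and tends to $+\infty$ at $z$ and at $\infty$. The number $\Phi(z,\theta)$ is one of its critical values. Otherwise a compactly supported gradient flow would carry $\{V_{z,\theta}\ge\Phi-\ep\}$ into $\{V_{z,\theta}\ge\Phi+\ep\}$ for some $\ep>0$, contradicting the definition of $\Phi$.

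With $g_\theta=2\partial U_\theta$, the critical points are the solutions of $(w-z)g_\theta(w)=t$. For $|w|>R+1$ we have
\[
|(w-z)g_\theta(w)-1|\le\frac{|z|+R+1}{|w|-R-1},
\]
so every critical point obeys the bound \eqref{eq:wbound}. Consequently the smooth map
\[
(w,\theta)\longmapsto\big(w-t/g_\theta(w),\,\theta\big),
\]
from $\{g_\theta(w)\ne0\}$ to $\C\times(0,1)$, is proper. Its fibre over $(z,\theta)$ is the set of critical points of $V_{z,\theta}$. By Sard's theorem, almost every $(z,\theta)$ has a neighborhood over which the fibres consist of finitely many smooth branches $w_j(z,\theta)$.

This neighborhood is covered by the sets $\{\Phi=\Phi_j\}$, where $\Phi_j=V_{z,\theta}(w_j(z,\theta))$. Two Lipschitz functions have the same gradient almost everywhere on the set where they agree. Since $w_j$ is critical,
\[
2\partial\Phi_j=\frac t{w_j-z},\qquad\partial_\theta\Phi_j=(U_1-U_0)(w_j).
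\]
Hence, almost everywhere, $w(z,\theta)$ is a critical point and $\partial_\theta\Phi=(U_1-U_0)(w(z,\theta))$. Integrating in $\theta$ completes the proof.
\end{proof}

We now prove Theorem \ref{thm:main} \eqref{it:clt}. Let $K$ be a closed disk containing the support of $\varphi$, and put $t_n=k_n/n$. Apply Lemma \ref{lm:interp} with $t_n$ and with $U_{n,\theta}=(1-\theta)\overline U_n+\theta\widehat U_n$, and denote the resulting points by $w_n(z,\theta)$. By \eqref{eq:PL}, Lemma \ref{lm:compare} and \eqref{eq:contr},
\begin{equation}\label{eq:lin}
\frac{L_{n,k_n}(\varphi)}{\sqrt n}=\frac1{2\pi}\int_K\int_0^1X_n\big(w_n(z,\theta)\big)\,d\theta\,\Delta\varphi(z)\,dm(z)+o_\P(1).
\end{equation}
By \eqref{eq:wbound}, the points $w_n(z,\theta)$ with $z\in K$ lie in a fixed closed disk $\mathcal D$.

We claim that for every $\delta>0$,
\begin{equation}\label{eq:inmeasure}
\kappa_n(\delta):=\big|\{(z,\theta)\in K\times(0,1):|w_n(z,\theta)-w_t(z)|>\delta\}\big|\xrightarrow{\ \P\ }0 .
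\end{equation}
By Lemma \ref{lm:chain}, $\sup_\theta\|U_{n,\theta}-U\|_\infty\to0$ in probability. Passing to subsequences, we may assume that this holds almost surely. Fix $\theta$. By \eqref{eq:contr} and Lemma \ref{lm:limit}, $H_{t_n}[U_{n,\theta}]\to H_t[U]$ pointwise and locally boundedly. By Lemma \ref{lm:limit} again, applied to smooth densities, these functions are, up to constants, potentials of positive measures supported in one compact set. The measures therefore converge weakly, and their Cauchy transforms converge in $L^1_{\rm loc}$. That is,
\[
2\partial H_{t_n}[U_{n,\theta}]\longrightarrow(1-t)g_{\mu_t}\quad\text{in }L^1(K).
\]
If $t>0$, then \eqref{eq:wbound} bounds the modulus of the left side from below, uniformly in $n$ and for almost every $(z,\theta)$. So $g_{\mu_t}\ne0$ almost everywhere. If $t=0$, this holds by assumption. In both cases $w_n(\cdot,\theta)\to w_t$ in measure on $K$, and \eqref{eq:inmeasure} follows by integrating in $\theta$. We also see that $w_t(z)\in\mathcal D$ for almost every $z\in K$.

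Let $\omega_n$ be the modulus of continuity of $X_n$ on $\mathcal D$. Then
\[
\int_K\int_0^1\big|X_n(w_n(z,\theta))-X_n(w_t(z))\big|\,d\theta\,dm(z)\le m(K)\,\omega_n(\delta)+2\|X_n\|_\infty\,\kappa_n(\delta).
\]
Letting $n\to\infty$ and then $\delta\to0$, Lemma \ref{lm:chain} and \eqref{eq:inmeasure} show that the left side tends to $0$ in probability. We may thus replace $w_n(z,\theta)$ by the deterministic point $w_t(z)$ in \eqref{eq:lin}. By \eqref{eq:moll}, we may then replace $\ell_\eta$ by $\log|\cdot|$ in the definition of $X_n$, at a cost $O(n^{-3})$ in $L^2(\P)$. The resulting expression is
\[
\frac1{\sqrt n}\sum_{i=1}^n\Big(\Lambda_t\varphi(\xi_i)-\int\Lambda_t\varphi\,d\mu\Big).
\]
Since $\sup_{w\in\mathcal D}\int\log^2|w-\xi|\,d\mu(\xi)<\infty$, Minkowski's inequality gives $\Lambda_t\varphi\in L^2(\mu)$. The classical central limit theorem finishes the proof. \qed

\section{Proof of Theorem \ref{thm:burgers}}

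We keep the notation of Section \ref{sec:clt}. Fix a compact interval $J'\subset J$ and $L_0>0$ such that $\psi$ is supported in the interior of $\mathcal K=[-L_0,L_0]\times J'$.

\subsection{The coordinates}
Put $q(s,z)=t\Gamma'(s)/(\Gamma(s)-z)$, which is holomorphic in $z$. The relation $z=z(s,p)$ of \eqref{eq:coord} reads $q(s,z)=u'(s)+ip$. Differentiating it gives
\[
q_z\,dz=(u''-q_s)\,ds+i\,dp,\qquad\text{where}\quad\Re(u''-q_s)=(V_z\circ\Gamma)''(s)=:-\frac1{\tau(s,p)} .
\]
Here $\tau(0,p)=\tau(p)>0$. Taking the real part and the Jacobian determinant, we get
\[
ds=-\tau\,\Re(q_z\,dz),\qquad|q_z|^2\,dm=\tau^{-1}\,ds\,dp .
\]
Since $p\mapsto z(0,p)$ is injective, $(s,p)$ are indeed coordinates near $z(0,J')$.

Let $h(z)=V_z(\Gamma(s(z)))$. By stationarity, $2\partial h=t/(\Gamma(s)-z)$. Hence $\Delta h=-2q_z\,\bar\partial s=\tau|q_z|^2$. Since also $|\nabla s|=\tau|q_z|$, we obtain
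\begin{equation}\label{eq:jac}
\Delta h\,dm=ds\,dp,\qquad|\nabla s|^2\,dm=\tau\,ds\,dp .
\end{equation}

\subsection{Reduction to a maximum along the curve}
By Definition \ref{def:sharp}, continuity, and the compactness of $J'$, there are constants $r_0,c,c',y_0>0$ such that the following hold for $z=z(s,p)$, with $p\in J'$ and $|s|$ small enough.
\begin{enumerate}[(i)]
\item For $|y|\le r_0$, we have $V_z(\Gamma(y))\le h(z)-c(y-s)^2$.
\item For $|y|,|r|\le r_0$, we have $V_z(\Gamma(y)+ir\Gamma'(y))\ge V_z(\Gamma(y))+c|r|$.
\item There is a loop winding around $z$ on which $V_z\le h(z)-c'$ outside $\Gamma([-r_0,r_0])$.
\item For $|y|\le y_0$, the segment $\{\Gamma(y)+ir\Gamma'(y):|r|\le r_0\}$ extends to a path from $z$ to $\infty$, on the rest of which $V_z\ge h(z)+c'$.
\end{enumerate}
Here $r_0$ and $c$ are chosen first, using the second derivative in (a) and the normal derivatives in (b). Then (iii) and (iv) follow by slightly perturbing the loop and the path, on which the extrema are strict. We also take $r_0$ so small that Lemma \ref{lm:chain} applies with $\beta=1$ to the disks contained in $D(w_0,3r_0)$.

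For $(x,p)\in\mathcal K$ and $z=z(n^{-1/3}x,p)$, define
\[
\widetilde V_z=V_z+n^{-1/2}X_n,\qquad h_n(z)=\max_{|y|\le r_0}\widetilde V_z(\Gamma(y)).
\]

\begin{lemma}\label{lm:onedim}
We have $\sup_{(x,p)\in\mathcal K}\big|H_{k/n}[\widehat U_n](z)-h_n(z)\big|=o_\P(n^{-2/3})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:chain}, we may work on the event $n^{-1/2}\|X_n\|_\infty\le n^{-9/20}$, whose probability tends to $1$. By \eqref{eq:contr} and the Lipschitz bound in Lemma \ref{lm:limit},
\[
H_{k/n}[\widehat U_n](z)=H_t[U+n^{-1/2}X_n](z)+O(1/n).
\]
By (i), $|h_n(z)-h(z)|\le n^{-9/20}$, and any maximizer $y^*$ in the definition of $h_n$ satisfies $|y^*|\le y_0$ for large $n$. By (iii) and \eqref{eq:loop}, $H_t[U+n^{-1/2}X_n](z)\le h_n(z)$.

For the lower bound, use the path of (iv) through $\Gamma(y^*)$. Off the normal segment, $\widetilde V_z\ge h_n(z)$. By (ii), the same is true on the part of the segment where $|r|\ge n^{-2/5}$, because $cn^{-2/5}\geq 2n^{-9/20}$ for large $n$. On the remaining part,
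\[
\widetilde V_z\ge h_n(z)-n^{-1/2}\omega_n(n^{-2/5}),
\]
where $\omega_n$ is now the modulus of continuity of $X_n$ on the closed disk of radius $2r_0$ about $w_0$. By Lemma \ref{lm:chain}, the last term has expectation $O(n^{-7/10}\sqrt{\log n})=o(n^{-2/3})$.
\end{proof}

\subsection{The Brownian limit}
Rescaling the variable along the curve, we can write
\begin{equation}\label{eq:expand}
nh_n(z)=nh(z)+\sqrt n\,X_n(w_0)+n^{1/3}\Psi_n(x,p),
\end{equation}
where
\begin{align*}
\Psi_n(x,p)&=\max_{|y|\le r_0n^{1/3}}\big(B_n(y)-Q_n(y;x,p)\big),\\
B_n(y)&=n^{1/6}\big(X_n(\Gamma(n^{-1/3}y))-X_n(w_0)\big),\\
Q_n(y;x,p)&=n^{2/3}\big(h(z)-V_z(\Gamma(n^{-1/3}y))\big).
\end{align*}
By Taylor's formula, $Q_n\to(x-y)^2/(2\tau(p))$ locally uniformly. By (i), $Q_n\ge c(x-y)^2$ on the whole range of $y$.

\begin{lemma}\label{lm:BM}
The functions $\Psi_n(x,p)$ converge in law to $\Psi(x,\tau(p))$ in $C(\mathcal K)$.
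\end{lemma}

\begin{proof}
We first show that $B_n\to\pi\sqrt{\varrho(0)}\,B$ in law, locally uniformly. By \eqref{eq:moll},
\[
\Var\big(B_n(y)-B_n(y')\big)=n^{1/3}\,\Var\Big(\log\frac{|\Gamma(n^{-1/3}y)-\xi_1|}{|\Gamma(n^{-1/3}y')-\xi_1|}\Big)+o(1).
\]
The logarithm has mean $O(n^{-1/3})$, since $u$ is smooth. The part of $\mu$ outside $\Gamma([-r_0,r_0])$ contributes $O(n^{-2/3})$ to its second moment. On the arc, substitute $\xi=\Gamma(n^{-1/3}v)$. By \eqref{eq:logdiff} and dominated convergence,
\[
\Var\big(B_n(y)-B_n(y')\big)\longrightarrow\varrho(0)\int_\R\log^2\Big|\frac{y-v}{y'-v}\Big|\,dv=\pi^2\varrho(0)\,|y-y'| .
\]
The last equality holds because the logarithm is $\pm\pi$ times the Hilbert transform of the indicator of the interval between $y$ and $y'$. As $B_n(0)=0$, the covariances converge to those of $\pi\sqrt{\varrho(0)}\,B$. The $n$ independent summands of $B_n(y)$ are $O(n^{-1/3}\log n)$, so Lindeberg's theorem gives convergence of the finite-dimensional distributions.

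Next, apply Lemma \ref{lm:chain} with $\beta=1$ to the disk of radius $Ln^{-1/3}$ about $w_0$. For $1\le L\le r_0n^{1/3}$ and $0<\delta\le L$, it gives
\begin{equation}\label{eq:tight}
\E\sup_{\substack{|y|,|y'|\le L\\|y-y'|\le\delta}}|B_n(y)-B_n(y')|\le C\sqrt{\delta\log(4L/\delta)}+Cn^{-1/3}\log^3n .
\end{equation}
This proves tightness, and hence the convergence of $B_n$.

It remains to localize the maximizer, as is usual in cube root asymptotics \cite{KP90}. Taking $\delta=L$ in \eqref{eq:tight} gives $\E\sup_{|y|\le L}|B_n(y)|\le C\sqrt L$. The choice $y=0$ shows that $\Psi_n\ge-C$ on $\mathcal K$. So for large $L$, a maximizer outside $[-L,L]$ can occur, for some $(x,p)\in\mathcal K$, only if $B_n(y)\ge cy^2/2$ for some $|y|>L$. By Markov's inequality on dyadic blocks, this has probability at most
\[
C\sum_{j\ge0}(2^jL)^{-3/2}\le CL^{-3/2}.
\]
The same argument applies to \eqref{eq:HL}. The maxima restricted to $[-L,L]$ converge in law in $C(\mathcal K)$ by the continuous mapping theorem. Letting $L\to\infty$ concludes the proof.
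\end{proof}

We can now count the zeros. Put $\varphi_n(z)=\psi(n^{1/3}s(z),p(z))$. Its support has area $O(n^{-1/3})$, and
\[
\Delta\varphi_n=n^{2/3}|\nabla s|^2\,\partial_x^2\psi+O(n^{1/3}),\qquad\text{so that}\quad\int|\Delta\varphi_n|\,dm=O(n^{1/3}).
\]
By Lemmas \ref{lm:compare} and \ref{lm:onedim}, replacing $F_{n,k}$ by $nh_n$ in \eqref{eq:PL} costs $O_\P(n^{1/3}\log n)+o_\P(n^{2/3})$. Now insert \eqref{eq:expand}. The middle term is constant in $z$ and contributes nothing. The other two are computed with \eqref{eq:jac} and $ds=n^{-1/3}dx$. We find
\[
\frac1{n^{2/3}}\sum_{P_n^{(k)}(\zeta)=0}\varphi_n(\zeta)=\frac1{2\pi}\iint\big(\psi+\tau(p)\,\Psi_n\,\partial_x^2\psi\big)\,dx\,dp+o_\P(1).
\]
By Lemma \ref{lm:BM}, this converges in law to the same integral with $\Psi(x,\tau(p))$ in place of $\Psi_n$. Finally,
\[
\frac{x^2}2+\tau\Psi(x,\tau)=\max_y\Big(xy-\frac{y^2}2+\tau\pi\sqrt{\varrho(0)}\,B(y)\Big)
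\]
is convex in $x$, with right derivative $\mathcal Y(x,\tau)$. Hence $1+\tau\,\partial_x^2\Psi=d_x\mathcal Y$ in the sense of distributions, and the theorem follows. \qed

\section{Proof of Theorem \ref{thm:size}}

By translation we assume that $z=0$, except in the last subsection. Write
\[
P(w)=\sum_{j=0}^na_jw^j,\qquad T(w)=\sum_{j=0}^ka_jw^j,\qquad f(w)=\frac{P(w)}{w^k}.
\]
Then $a_k=P^{(k)}(0)/k!$, and $b_i$ is the coefficient of $w^k$ in $P(w)/(1-w/\xi_i)$. Expanding the geometric series gives
\begin{equation}\label{eq:bT}
b_i=T(\xi_i)\,\xi_i^{-k}.
\end{equation}
Note that $0<M<\infty$.

Call $\lambda>0$ \emph{regular} if it is not the modulus of a critical value of $f$. The lemniscate $\mathcal L_\lambda=\{|f|=\lambda\}$ is then a finite union of disjoint smooth Jordan curves. On a line, $|P(w)|^2-\lambda^2|w|^{2k}$ is a real polynomial of degree $2n$. On a circle, it is a trigonometric polynomial of degree at most $n$. So $\mathcal L_\lambda$ meets every line, and every circle that it does not contain, in at most $2n$ points.

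\subsection{The upper bound}
Let $\lambda>M$ be regular, and let $\Omega$ be the component of $\{|f|>\lambda\}$ containing the pole $0$. By the definition of $M$, the set $\Omega$ is bounded. Its closure contains no root of $P$. With
\[
\omega=\frac{dw}{w(1-w/\xi_i)}=d\log\frac w{w-\xi_i},
\]
the residue theorem gives $2\pi\sqrt{-1}\,b_i=\int_{\partial\Omega}f\omega$.

The form $\omega/f$ is holomorphic on $\overline\Omega$, and $\bar f=\lambda^2/f$ on $\partial\Omega$. Hence $\int_{\partial\Omega}\bar f\omega=0$, that is, $\int_{\partial\Omega}f\bar\omega=0$. Subtracting, we get
\[
|b_i|=\frac1\pi\Big|\int_{\partial\Omega}f\,\Im\omega\Big|\le\frac\lambda\pi\int_{\partial\Omega}\Big|d\arg\frac w{w-\xi_i}\Big| .
\]
The level sets of this argument modulo $\pi$ are the circles and the line through $0$ and $\xi_i$. Each of them meets $\partial\Omega$ at most $2n$ times, so the last integral is at most $2\pi n$. Letting $\lambda\downarrow M$ gives $|b_i|\le2nM$. The bound on $a_k$ follows from \eqref{eq:avg}.

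\subsection{The lower bound}
The key is the following identity. It pairs the numbers $b_i$, which are integrals of $f$ around $0$, with integrals of $1/f$ from $0$ to $\infty$.

\begin{lemma}\label{lm:identity}
For every piecewise smooth path $\sigma$ from $0$ to $\infty$ that avoids the roots of $P$ and ends along a ray,
\[
\sum_{i=1}^nb_i\int_\sigma\frac{dw}{f(w)(w-\xi_i)}=1 .
\]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:wronski}
TP'-T'P=w^k\sum_{i=1}^nb_i\,\frac{P(w)}{w-\xi_i}.
\end{equation}
By continuity we may assume that the roots are simple. The left side equals $T(P-T)'-T'(P-T)$, so it is divisible by $w^k$, and its degree is at most $n+k-1$. After division by $w^k$, both sides are thus polynomials of degree less than $n$. By \eqref{eq:bT}, both take the value $b_iP'(\xi_i)$ at $\xi_i$. This proves \eqref{eq:wronski}.

Dividing by $P^2$, we get
\[
-\Big(\frac TP\Big)'=\frac1{f(w)}\sum_{i=1}^n\frac{b_i}{w-\xi_i}.
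\]
Since $T/P$ equals $1$ at the origin and $0$ at infinity, integration along $\sigma$ gives the lemma.
\end{proof}

We next choose a path on which $|f|$ is large and whose length is controlled. Fix a regular $\lambda\in(M/2,M)$. In the Riemann sphere, $0$ and $\infty$ lie in the same component of $\{|f|>\lambda\}$. The complement of this component is a finite union of disjoint closed Jordan domains bounded by curves of $\mathcal L_\lambda$. Follow a fixed ray from $0$. On meeting one of these domains, follow its boundary to the last point where the ray meets it, and then continue along the ray. We obtain a simple piecewise smooth path $\sigma$, contained in the union of the ray and $\mathcal L_\lambda$, on which $|f|\ge\lambda$.

\begin{lemma}\label{lm:length}
Either $|a_k|\ge M/5$, or every root $\xi$ of $P$ satisfies
\[
\int_\sigma\frac{|dw|}{|f(w)|\,|w-\xi|}\le\frac{Cn^3}M ,
\]
where $C$ is an absolute constant.
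\end{lemma}

\begin{proof}
Write $w-\xi=e^{x+i\theta}$, so that $|dw|/|w-\xi|\le|d\theta|+|dx|$. With finitely many exceptions, the lines through $\xi$ and the circles centered at $\xi$ meet $\sigma$ in at most $2n+2\le3n$ points. Therefore
\begin{equation}\label{eq:crofton}
\int_\sigma\frac{|dw|}{|f(w)|\,|w-\xi|}\le\frac{3\pi n}\lambda+3n\int_\R G(x)\,dx ,
\end{equation}
where $G(x)\le1/\lambda$ is the maximum of $1/|f|$ on $\sigma\cap\{|w-\xi|=e^x\}$, and $G(x)=0$ if this set is empty.

Let $E$ be the set of $x$ within distance $\log(10n)$ of $\log|a-\xi|$ for some $a\in\{0,\xi_1,\dots,\xi_n\}\setminus\{\xi\}$. It contributes at most $2n\log(10n)/\lambda$ to $\int G$. Its complement consists of at most $n+1$ intervals. Fix one of them, $I$. For $x\in I$, each of the $n+k$ linear factors $w-a$ in the numerator and denominator of $f$ equals either $w-\xi$ or $\xi-a$, up to a relative error at most $1/(10n)$. Hence
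\[
f(w)=c\,(w-\xi)^j\,(1+\ep(w)),\qquad|\ep(w)|\le\tfrac12 .
\]
Here $c\ne0$ and $j$ depend only on $I$, and $j$ is the number of zeros minus the number of poles of $f$ in $D(\xi,e^x)$.

Suppose that $j\ne0$. Where $G(x)\neq0$, we have $\frac32|c|e^{jx}\ge\lambda$ and $G(x)\le2|c|^{-1}e^{-jx}$. So $\int_IG\le3/\lambda$. If this case occurs for every interval and every root, then \eqref{eq:crofton} gives the second alternative.

Suppose instead that $j=0$ for some root and some interval, and take $x\in I$. The disk $D(\xi,e^x)$ contains the zero $\xi$, so it must also contain the pole $0$. As $x\notin E$, we have $|\xi|\le e^x/20$. Every path from $0$ to $\infty$ meets the boundary of the disk, whence $M\le\frac32|c|$. Cauchy's formula on this circle gives
\[
|a_k-c|=\frac1{2\pi}\Big|\oint(f(w)-c)\frac{dw}w\Big|\le\frac{|c|}2\cdot\frac{20}{19}.
\]
Thus $|a_k|\ge|c|/3\ge M/5$.
\end{proof}

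In the first case of Lemma \ref{lm:length}, the identity \eqref{eq:avg} gives $\max_i|b_i|\ge M/(5n)$. In the second, Lemma \ref{lm:identity} gives $1\le Cn^4\max_i|b_i|/M$. This proves Theorem \ref{thm:size} \eqref{it:det}.

\subsection{Random roots}
As in \cite{ANP26,Jal26}, we use that $P^{(k)}(z)$ is an affine function of each root. Almost surely $P(z)\neq0$. Put $P_{[i]}(w)=P(w)/(w-\xi_i)$ and
\[
A_i=\frac{P_{[i]}^{(k)}(z)}{k!},\qquad A_i'=\frac{P_{[i]}^{(k-1)}(z)}{(k-1)!}.
\]
These two variables are independent of $\xi_i$, and by the Leibniz rule,
\[
\frac{P^{(k)}(z)}{k!}=(z-\xi_i)A_i+A_i',\qquad b_i=(z-\xi_i)A_i .
\]
Suppose that $|P^{(k)}(z)|/k!\le\delta M$. By part \eqref{it:det}, there is an index $i$ with $|b_i|\ge M/(Cn^4)>0$. For this index, $A_i\neq0$ and
\[
\Big|\xi_i-z-\frac{A_i'}{A_i}\Big|\le Cn^4\delta\,|z-\xi_i|\le C(\mu,K)\,n^4\delta .
\]
For each fixed $i$, condition on the other roots. By the Frostman condition, this event has probability at most $C(\mu,K)(n^4\delta)^\alpha$. Summing over $i$ and using $\alpha\le1$ proves part \eqref{it:ball}. \qed

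\end{document}
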